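\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=.95in]{geometry}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\F{\mathbb F}
\def\SL{{\rm SL}}\def\GL{{\rm GL}}
\def\cB{\mathcal B}\def\cL{\mathcal L}\def\cP{\mathcal P}\def\cQ{\mathcal Q}
\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cU{\mathcal U}
\def\cV{\mathcal V}\def\fa{\mathfrak a}\def\ep{\varepsilon}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\Nm}{N}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{Infinitely many $\SL_2(\Z)$-irregular primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A prime $p$ is irregular in the sense of Buzzard if some cuspidal eigenform of level one and weight at most $p+1$ is non-ordinary at $p$. The first two such primes are $59$ and $79$, and Buzzard and Gee recorded the question of whether there are infinitely many. We prove that there are at least $x^{2/3-o(1)}$ of them up to $x$. The proof combines octahedral Galois representations and theta cycles with a sieve for the prime values of a thin polynomial.
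\end{abstract}

\maketitle

\section{Introduction}

Buzzard \cite{Buz} introduced a notion of regularity for primes in his study of the slopes of modular forms. An odd prime $p$ is \emph{$\SL_2(\Z)$-irregular} if there is a normalized cuspidal eigenform $\sum a(n)q^n$ of level one and weight $k\le p+1$ for which $a(p)$ lies in a prime $\mathfrak p$ above $p$. Such a form is called non-ordinary at $p$. The condition amounts to a congruence of Ramanujan's type,
\begin{equation}\label{eq:cong}
a(pn)\equiv0\pmod{\mathfrak p}\qquad\text{for all }n.
\end{equation}
The bound on the weight is essential, since every prime admits such congruences in large weights (see for example \cite{JMO}).

Irregular primes account for much of the unexpected behavior of slopes. The smallest one, $p=59$, gave the counterexample of Buzzard and Calegari \cite{BC} to the Gouv\^ea--Mazur conjecture. Bergdall and Pollack \cite{BP} proved that if $p$ is irregular, then $U_p$ has a non-integral slope on $S_k(\Gamma_0(p))$ for some even $k$. Buzzard and Gee \cite{BG} point out that neither the regular nor the irregular primes are known to be infinite in number. Here we answer the second of these questions.

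\begin{theorem}\label{thm:main}
There are infinitely many $\SL_2(\Z)$-irregular primes. More precisely, there is a constant $C_0$ with the following property. For all large $x$, there are at least $x^{2/3}(\log x)^{-C_0}$ primes $p\le x$ with $p\equiv3\pmod 8$ such that \eqref{eq:cong} holds for a cuspidal eigenform of level one and weight $(p+5)/4$.
\end{theorem}

\begin{remark}
By \cite{BP}, non-integral $p$-adic slopes therefore occur in tame level one for infinitely many $p$. Our argument says nothing about regular primes.
\end{remark}

The non-ordinary form at $59$ has weight $16$. Swinnerton-Dyer \cite{SD} predicted, and Haberland \cite{Hab} proved, that its Galois representation modulo $59$ is octahedral. Octahedral fields ramified at one prime, and the forms attached to them, were studied further by Doud \cite{Doud} and by Kiming and Verrill \cite{KV}. We use this known connection. The difficulty is to produce infinitely many suitable fields, and for this we prove the following.

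\begin{theorem}\label{thm:primes}
There is a constant $C_0$ such that, for all large $x$, at least $x^{2/3}(\log x)^{-C_0}$ primes $p\le x$ have the form
\begin{equation}\label{eq:form}
p=(5y+32b^3)^2+2y^2,\qquad y,b\in\Z,\quad (b,3p)=1.
\end{equation}
\end{theorem}

The values of this polynomial are as sparse as those of $a^2+b^6$. Friedlander and Iwaniec found primes of the form $a^2+b^4$ in \cite{FI}, and of the form $a^2+b^6$ in \cite{FI2} on the assumption that exceptional characters exist. Heath-Brown \cite{HB2} reached the same density unconditionally for $x^3+2y^3$. Merikoski \cite{Mer} treated $ax^2+by^3$ under a conjecture on Hecke eigenvalues. Grimmelt, Merikoski, Pandey and Pascadi \cite{GMPP} count primes $n^2+h$ for almost all small $h$, but we need $h$ to lie in a sparse set.

Section~\ref{sec:back} collects the tools which we need. In Section~\ref{sec:forms} we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:primes}, and in Section~\ref{sec:sieve} we reduce the latter to a bilinear estimate, following the framework of \cite{FoI,FI}. Section~\ref{sec:bil} contains the main step. We take $b$ to be a product of many primes and keep some of them outside Cauchy's inequality. The average over one of these primes then leads to a trilinear sum in three independent moduli. The last three sections treat the three kinds of characters which appear.

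\section{Background}\label{sec:back}

We write $e(x)=e^{2\pi ix}$, and $\ep$ denotes an arbitrarily small positive number.

We begin with lattices, all of which have rank two. Suppose that $z_1,z_2$ are primitive vectors of $\Lambda$ and that $a$ divides their determinant in a basis of $\Lambda$. Then $z_2\equiv\rho z_1\pmod{a\Lambda}$ for a unique $\rho\in(\Z/a\Z)^\times$, which we denote by $z_2/z_1$. If this ratio is also defined in a sublattice, then the two ratios agree.

A sublattice of $\Z^2$ has \emph{level} $k$ if it has the form
\[
\Z v+k\Z^2=\{z:\ k\mid\det(v,z)\}
\]
with $v$ primitive. It has index $k$, and each primitive vector lies in exactly one lattice of level $k$. We often use the fact that a symmetric convex region of area $S$ contains $O(1+S/\operatorname{covol}\Lambda)$ primitive vectors of $\Lambda$.

\begin{lemma}\label{lem:lattice}
Suppose that $v,v'$ span a sublattice of index $j$ in a lattice $\Omega$. The number of embeddings $\phi:\Omega\to\Z^2$ with image of index $n$ and with $|\phi(v)|\le U$, $|\phi(v')|\le U'$ is $\ll UU'j^{-1}\log2n$.
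\end{lemma}

\begin{proof}
Declare $v/U$ and $v'/U'$ to be orthonormal. Then $\phi$ has norm at most $2$, and $\Omega$ has a basis $v_1,v_2$ with lengths $\lambda_1\le\lambda_2$ and $\lambda_1\lambda_2\ll UU'/j$. Write $\phi(v_1)=gu$ with $u$ primitive and $g\mid n$. The vector $\phi(v_2)$ lies on one of two lines parallel to $u$, so it has $O(\lambda_2/|u|)$ possible values. Now sum over $|u|\le2\lambda_1/g$ and over $g$.
\end{proof}

Suppose that $G$ is smooth on a bounded box and that its derivatives of order $i$ are $\ll_iH^i$. After multiplying by a cutoff we have $\widehat G(\xi)\ll_i(1+|\xi|/H)^{-i}$. By Fourier inversion, we may replace $G(x)$ in a sum by $e(\xi\cdot x)$ at the cost of a factor $H^{O(1)}$, where the exponent depends only on the dimension. We call this \emph{separating variables}. If $G$ depends on further parameters, with uniform bounds, then a bounded function of those parameters remains in the sum.

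Besides the classical large sieve for characters, we need three other large sieve inequalities. If $\cQ$ is a fixed irreducible integral quadratic polynomial, then Balog, Blomer, Dartyge and Tenenbaum \cite{BBDT}, extending \cite{FoI}, showed that
\begin{equation}\label{eq:roots}
\sum_{U<d\le2U}\ \sum_{\cQ(\nu)\equiv0\,(d)}\Big|\sum_{n\le V}\alpha_ne(\nu n/d)\Big|^2\ll(U+V)\sum|\alpha_n|^2.
\end{equation}
If $\alpha_z$ is supported on an $N_1\times N_2$ box in $\Z^2$ and $\xi$ runs over $\delta$-separated points of $(\R/\Z)^2$, then \cite{Hux}
\begin{equation}\label{eq:ls2}
\sum_\xi\Big|\sum_z\alpha_ze(\xi\cdot z)\Big|^2\ll(N_1+\delta^{-1})(N_2+\delta^{-1})\sum|\alpha_z|^2.
\end{equation}
Finally, let $\delta_i\equiv1\pmod3$ run over squarefree Eisenstein integers of norm at most $U_i$. For $|\alpha|,|\alpha'|\le1$, Heath-Brown's cubic large sieve \cite[Theorem 2]{HB1} gives
\begin{equation}\label{eq:cubic}
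\sum_{\delta_1,\delta_2}\alpha_{\delta_1}\alpha'_{\delta_2}\Big(\frac{\delta_2}{\delta_1}\Big)_3\ll(U_1U_2)^{1+\ep}\min(U_1,U_2)^{-1/3}.
\end{equation}

A unit or a character modulo $a$ has $O(a^\ep)$ cube roots. Therefore
\begin{equation}\label{eq:few}
\#\{\psi\bmod a:\ \cond\psi^3\le V\}\ll a^\ep V.
\end{equation}
For most moduli, only characters of small conductor can have large sums.

\begin{lemma}\label{lem:char}
Fix $K$. Suppose that $2\le Z\le H\le U^{1/100}$, that $U,T\le Z^K$, and that $|u_n|\le1$. For all but $O_K(T/H)$ of the integers $a\le T$, every primitive character $\chi$ whose conductor divides $a$ and exceeds $H^4$ satisfies
\[
\Big|\sum_{n\le U}u_n\chi(n)\Big|\le U/H.
\]
\end{lemma}

\begin{proof}
Consider the characters with conductor in $(V,2V]$ for which the inequality fails. Let $j$ be the least positive integer with $U^j\ge V^2$. Applying the large sieve to the $j$th power of the sum shows that there are $\ll Z^\ep H^{2j}\le Z^\ep H^2V^{1/25}$ of them. Each conductor divides at most $T/V$ integers $a\le T$. The lemma follows on summing over dyadic $V$ between $H^4$ and $T$.
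\end{proof}

\section{Constructing non-ordinary forms}\label{sec:forms}

If $p$ has the form \eqref{eq:form}, then
\[
27p=(27y+160b^3)^2+256(2b^2)^3.
\]
Theorem~\ref{thm:main} is therefore a consequence of Theorem~\ref{thm:primes} and the next result.

\begin{proposition}\label{prop:forms}
Suppose that $p\ge5$ is prime and that $27p=r^2+256s^3$, where $r,s\in\Z$ and $(s,3p)=1$. Then $p\equiv3\pmod8$, and some cuspidal eigenform of level one and weight $(p+5)/4$ is non-ordinary at $p$.
\end{proposition}

\begin{proof}
We have $(r,6)=1$, so $p\equiv3\pmod8$. Let $L$ be the splitting field of
\[
g(T)=T^4+pT+ps.
\]
This polynomial has discriminant $-p^3r^2$. Suppose that $\ell\ne p$ is a prime dividing $r$, so that $\ell\ge5$. Since $4g-Tg'=p(3T+4s)$, the reduction of $g$ modulo $\ell$ has one double root and two simple roots. Inertia at $\ell$ can thus only interchange two roots. It also fixes the square root of the discriminant, so it is trivial. Hence $L$ is unramified at all finite primes other than $p$.

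The polynomial $g$ is Eisenstein at $p$, and $p\equiv3\pmod4$. So inertia at $p$ is generated by a $4$-cycle, and the decomposition group is dihedral of order $8$. By Minkowski's theorem the inertia groups generate $\operatorname{Gal}(L/\Q)$. This group is therefore not dihedral of order $8$, and must be $S_4$. Complex conjugation is a transposition because the discriminant is negative.

Embed $S_4$ in ${\rm PGL}_2(\mathbb C)$. By a theorem of Tate \cite[\S6]{Serre}, the resulting projective representation has a linear lift unramified outside $p$. Its reduction modulo a prime above $p$ is a representation
\[
\bar\rho:\operatorname{Gal}(\overline\Q/\Q)\longrightarrow\GL_2(\overline\F_p)
\]
with the same projective kernel, since $p\nmid24$. Thus $\bar\rho$ is odd, and it is irreducible on the decomposition group at $p$.

By Khare's theorem \cite{Khare}, every odd irreducible $\bar\rho$ which is unramified outside $p$ arises from a cuspidal eigenform of level one. After a twist by a power of the cyclotomic character, we may take this eigenform $f$ to have weight $k\le p+1$ \cite[Theorem 3.4]{Edi}. The representation of an ordinary form is reducible at $p$ \cite[Theorem 2.5]{Edi}, so $f$ is non-ordinary.

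By \cite[Theorem 2.6]{Edi}, the projective image of inertia now has order $(p+1)/(k-1,p+1)$. Since this order is $4$, we have $k=(p+5)/4$ or $k=(3p+7)/4$. In the second case we use the theta operator $\Theta=q\,d/dq$. The theta cycle of a non-ordinary form has a low point at $\Theta^{p+1-k}f$, with filtration $p+3-k=(p+5)/4$ \cite[Proposition 3.3]{Edi}. This is an eigenform modulo $p$ which is killed by $U_p$, and the Deligne--Serre lemma lifts its eigenvalues to characteristic zero.
\end{proof}

\subsection{Examples}
The pair $(r,s)=(43,-1)$ gives $p=59$ and weight $16$. Taking $b=1$ and $y=-7,-3,-9$ in \eqref{eq:form} gives $p=107,307,331$, with weights $28,78,84$.

\section{Detecting primes}\label{sec:sieve}

Fix a large integer $J$ and let $Z\to\infty$. For $1\le j\le J$ put $Y_j=Z^{J+j}$, and let $\cP_j$ be the set of primes in $(Y_j,2Y_j]$. Define
\[
\cB=\cP_1\cdots\cP_J,\qquad B=Y_1\cdots Y_J,\qquad P=Y_1,\qquad X=(32\cdot8^JB^3)^2,\qquad\cL=\log X.
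\]
Implied constants may depend on $J$ unless we say otherwise. Let $\cQ(y,t)=(5y+t)^2+2y^2$, and fix a non-zero smooth function $F\ge0$ supported on $[1,2]$. Set
\[
\fa(n)=F(n/X)\,\#\{(y,b)\in\Z\times\cB:\ \cQ(y,32b^3)=n\},\qquad
A=\sum_{b\in\cB}\int_\R F\big(\cQ(y,32b^3)/X\big)\,dy.
\]
Then $A\asymp X^{1/2}B\cL^{-J}\asymp X^{2/3}\cL^{-J}$.

Let $g(d)$ be the proportion of residues $\nu$ modulo $d$ with $\cQ(\nu,32)\equiv0$. We have $g(2)=1/2$, $g(3)=1/3$, and $g(p)=\big(1+(\frac{-2}p)\big)/p$ for $p\ge5$. In particular
\[
\mathfrak S=\prod_p(1-g(p))(1-1/p)^{-1}>0.
\]
We need two estimates, of which the first is standard.

\begin{proposition}\label{prop:I}
For every $\delta>0$ there is $\delta'>0$ such that
\[
\sum_{d\le X^{2/3-\delta}}\Big|\sum_{d\mid n}\fa(n)-g(d)A\Big|\ll AX^{-\delta'}.
\]
\end{proposition}

For the second, let $\beta$ be a bounded function supported on primitive vectors $z\in\Z^2$ with $|z|^2\asymp N$. We call $\beta$ \emph{balanced} if, for every $K$, its sum over the intersection of any residue class with any rectangle parallel to the axes is $O_K(N\cL^{-K})$.

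\begin{proposition}\label{prop:II}
Suppose that $\theta>0$, that $J$ is sufficiently large in terms of $\theta$, and that $X^{1/3+\theta}\le N\le X^{1/2-\theta}$. If $\beta$ is balanced, then for every $K$ we have
\begin{equation}\label{eq:II}
\sum_{\substack{w\ \mathrm{primitive}\\|w|^2\ll X/N}}\Big|\sum_{b\in\cB}\ \sum_{\det(w,z)=32b^3}\beta_z\Big|\ll_KX^{1/2}B\cL^{-K}.
\end{equation}
\end{proposition}

Proposition~\ref{prop:II} is proved in Sections~\ref{sec:bil}--\ref{sec:small}. In this section we prove Proposition~\ref{prop:I} and deduce Theorem~\ref{thm:primes}.

\begin{proof}[Proof of Proposition~\ref{prop:I}]
We follow \cite{FoI}. If $(b,d)=1$, then $d\mid\cQ(y,32b^3)$ exactly when $y\equiv\nu b^3\pmod d$ for a root $\nu$ of $\cQ(\nu,32)$. If $(b,d)>1$, then either condition implies that $d\mid\cQ(y,32b^3)$ and $(y,b)>1$. We may therefore count the pairs $(\nu,y)$ for all $b$, with a total error $O(X^\ep A/P)$.

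Apply Poisson summation in $y$. The zero frequency gives $g(d)A$. For $U<d\le2U$, the frequencies $|h|>H=UX^{\ep-1/2}$ are negligible. After separating the variables $h,d,b$, the remaining frequencies contribute
\[
\ll X^{O(\ep)}\frac{X^{1/2}}U\sum_{U<d\le2U}\sum_\nu\Big|\sum_{1\le h\le H}\sum_{b\in\cB}\alpha_{h,b}\,e(\nu hb^3/d)\Big|
\]
for some $|\alpha_{h,b}|\le1$. We have $hb^3\ll UX^\ep$. By Cauchy's inequality and \eqref{eq:roots}, the last expression is $\ll X^{1/2+O(\ep)}(HB)^{1/2}\ll X^{1/3+O(\ep)}U^{1/2}$, which suffices.
\end{proof}

Write $u(n)=\log n/\cL$ and $A^*=\mathfrak SA/\cL$. Let $\cR_\eta$ be the set of positive integers with no prime factor below $X^\eta$. For intervals $I_1,\dots,I_r$, let $\phi_{I_1,\dots,I_r}$ be the convolution of the functions $1_{I_i}(u)/u$. Put
\[
\phi_\eta=\sum_{r\ge1}\frac1{r!}\,\phi_{[\eta,\infty),\dots,[\eta,\infty)}\qquad(r\text{ intervals in the $r$th term}).
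\]
Then $\eta\phi_\eta(u)$ is Buchstab's function at $u/\eta$, and so equals $e^{-\gamma}+O(e^{-u/\eta})$.

Suppose that $\eta$ is small compared with $\delta$, that $m\in\cR_\eta$, and that $m\le X^{2/3-2\delta}$. The fundamental lemma of the sieve \cite[Corollary 6.10]{Opera}, with level $X^\delta$, gives
\begin{equation}\label{eq:FL}
\sum_{n\in\cR_\eta}\fa(mn)=g(m)A^*\phi_\eta(1-u(m))\big(1+O(e^{-\delta/\eta})+o(1)\big)+E_m.
\end{equation}
The implied constant is absolute, and $\sum_m|E_m|=o(A^*)$ by Proposition~\ref{prop:I}.

\begin{lemma}\label{lem:box}
Let $J$ be as in Proposition~\ref{prop:II}. Suppose that $I_1,\dots,I_r\subset(0,1]$ are fixed closed intervals and that $I_1+\dots+I_s\subset[\frac13+2\theta,\frac12-2\theta]$ for some $s<r$. Then
\[
\sum_{u(p_i)\in I_i}\fa(p_1\cdots p_r)=\big(\phi_{I_1,\dots,I_r}(1)+o(1)\big)A^*.
\]
\end{lemma}

\begin{proof}
Write the sum as $\sum\alpha(m)\beta_0(n)\fa(mn)$, where $n=p_1\cdots p_s$. For a small $\eta'>0$ define
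\[
h=\phi_{I_1,\dots,I_s}/\phi_{\eta'},\qquad\beta(n)=\beta_0(n)-h(u(n))1_{\cR_{\eta'}}(n).
\]
The function $h$ is bounded and is Lipschitz apart from at most two jumps. Identify $\Z[\sqrt{-2}]$ with $\Z^2$. We claim that $\beta(\Nm z)$, restricted to primitive $z$ with $N<\Nm z\le2N$, is balanced.

For this it is enough to consider moduli $q\le\cL^K$, and sectors of annuli in place of rectangles. Elements with a repeated prime factor, or with a rational prime factor, are negligible. By Mitsui's theorem \cite{Mit}, prime elements of norm at least $X^{\eta'}$ are equidistributed in sectors and in the invertible classes modulo $q$, with an error which saves any power of $\cL$. Apply this to each prime factor of $z$. It shows that $\beta_0(\Nm z)$ and $1_{\cR_{\eta'}}(\Nm z)$ are equidistributed in the same sense, with radial densities in the ratio $\phi_{I_1,\dots,I_s}:\phi_{\eta'}$. The claim follows by partial summation.

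The sequence $\fa$ counts norms of elements $\pi=x+y\sqrt{-2}$ with $x-5y=32b^3$. An imprimitive $\pi$ of odd norm has $(y,b)>1$, so such elements contribute $O(X^\ep A/P)$. A primitive $\pi$ of norm $mn$ factors uniquely up to sign as $w_0z$, with $\Nm w_0=m$ and $\Nm z=n$. Let $w$ be the conjugate of $(-5+\sqrt{-2})w_0$. It is primitive because $3\nmid m$, and $x-5y=\det(w,z)$. Remove the weight $F$ by Mellin inversion and split $n$ into dyadic ranges. Proposition~\ref{prop:II} then gives $\sum\alpha(m)\beta(n)\fa(mn)=o(A^*)$.

It remains to evaluate $\sum_m\alpha(m)\sum_{n\in\cR_{\eta'}}h(u(n))\fa(mn)$. Here $u(n)=1-u(m)+O(1/\cL)$. We apply \eqref{eq:FL} with $\eta'$ in place of $\eta$ and with $\delta=\theta/2$. Those $m$ for which $1-u(m)$ is within $O(1/\cL)$ of a jump contribute $o(A^*)$. By Mertens' theorem the result is
\[
A^*\phi_{I_1,\dots,I_r}(1)\big(1+O(e^{-\theta/2\eta'})\big)+o(A^*).
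\]
Since $\eta'$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
We choose $\eta$, $\theta$ and $J$ in that order. Define
\[
M(n)=\sum_{d\mid n,\ d<X^{1/3}}\mu(d).
\]
For squarefree $n=p_1\cdots p_r$ this is a function $M(\mathbf u)$ of $\mathbf u=(u(p_1),\dots,u(p_r))$. Let $\mathfrak m$ be the measure given by $du_1\cdots du_{r-1}/(r!\,u_1\cdots u_r)$ on each simplex $u_1+\dots+u_r=1$, $u_i\ge\eta$. The point with $r=1$ has mass $1$.

Apply \eqref{eq:FL} with $\delta=1/16$. Since the sum of $g(d)$ over $d\in\cR_\eta$ with $d\le X$ is $O(1/\eta)$, we obtain
\begin{equation}\label{eq:M}
\frac1{A^*}\sum_{n\in\cR_\eta}\fa(n)M(n)=\int M\,d\mathfrak m+O\big(\eta^{-2}e^{-1/16\eta}\big)+o(1).
\end{equation}
We divide the composite $n$ into three classes, and we divide the simplices with $r\ge2$ in the same way.

Suppose first that $n$ has no divisor in $[X^{1/3},(2X)^{1/2}]$. Then $n$ is a prime times an integer $n'$ with $1<n'<X^{1/3}$, and $M(n)=\sum_{d\mid n'}\mu(d)=0$.

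Suppose next that $n$ has a divisor $d$ with $u(d)\in[\frac13+3\theta,\frac12-3\theta]$. Cover the corresponding vectors $\mathbf u$ by small boxes and apply Lemma~\ref{lem:box}. The boundary of this class, the discontinuities of $M$, and the loci $u_i=u_j$ lie in finitely many hyperplanes of measure zero. So this class makes the same contribution to the two sides of \eqref{eq:M}, up to $o(1)$.

Every other composite $n$ has a divisor $d\le(2X)^{1/2}$ with $u(d)$ within $3\theta$ of $\frac13$ or $\frac12$. By \eqref{eq:FL}, this class contributes $O_\eta(\theta)+o(1)$ to each side. We conclude that
\[
\frac1{A^*}\sum_p\fa(p)=1+O\big(\eta^{-2}e^{-1/16\eta}\big)+O_\eta(\theta)+o(1),
\]
with implied constants independent of $J$. For suitable $\eta$ and $\theta$ this exceeds $1/2$. A prime has at most four representations as $x^2+2y^2$, so $\gg X^{2/3}\cL^{-J-1}$ primes in $[X,2X]$ have the form \eqref{eq:form}.
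\end{proof}

\section{The bilinear sum}\label{sec:bil}

We now begin the proof of Proposition~\ref{prop:II}. A \emph{bounded power} will mean $Z^c$, where $c$ is an absolute constant (in particular, independent of $J$). Only finitely many bounded powers occur, and we take $J$ so large that all of them are below $P^{1/100}$. We write $U\gtrsim V$ if $|U|$ is at least $V$ divided by a bounded power.

Write $B=Z^\sigma$. The sums of $i$ distinct elements of $\{J+2,\dots,2J\}$ fill an interval of integers, and for $2\le i\le J-4$ there is no gap between this interval and the next one. So every integer in $[3J,\sigma-4J]$ is such a sum. Since $\sigma\asymp J^2$ and $J$ is large, we can choose $I\subset\{2,\dots,J\}$ such that $C=\prod_{j\in I}Y_j$ satisfies $Z\le CN/B^3<Z^2$. Put $D=NC^3/B^3$. Then
\begin{equation}\label{eq:D}
ZC^2\le D<Z^2C^2,\qquad D\ge Y_J^{20}.
\end{equation}

Factor each $b\in\cB$ as $b=cpm$, where $c\in\prod_{j\in I}\cP_j$ and $p\in\cP_1$, and put $k=32m^3$. Then $kp^3\asymp N/D$. Given a primitive $w$, every $z$ in \eqref{eq:II} lies in the lattice of level $kp^3$ which contains $w$. We apply Cauchy's inequality to the $O(XB/NC)$ triples $(w,m,p)$. It is then enough to prove, for every $K$, that
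\begin{equation}\label{eq:S}
\cS:=\sum_{m,p}\ \sum_{w\in\Z^2}W\Big(\frac w{\sqrt{X/N}}\Big)\sum_{\Lambda\text{ of level }kp^3}\Big|\sum_c\sum_{\substack{z\in\Lambda\\\det(w,z)=kp^3c^3}}\beta_z\Big|^2\ll NBC\cL^{-K}.
\end{equation}
Here $W\ge0$ is a smooth majorant with compact support. There are at most $B/C$ pairs $(m,p)$.

Expand the square, with variables $z_1,c_1$ and $z_2,c_2$. We have $\det(z_1,z_2)=kp^3a$ for some $a\ll D$. If $a=0$, then $z_1=z_2$ and $c_1=c_2$. These terms contribute $\ll CB^3\le NC^2/Z$ for each $(m,p)$. If $a\ne0$, then
\begin{equation}\label{eq:w}
w=(c_2^3z_1-c_1^3z_2)/a.
\end{equation}
The vectors $w,z_1$ span a sublattice of index $c_1^3/(a,c_1^3,c_2^3)$ in the lattice generated by $w,z_1,z_2$. By Lemma~\ref{lem:lattice}, the number of terms with given $m,p,a,c_1,c_2$ is $\ll(a,c_1^3)N\cL/D$. Hence the terms with $(c_1,c_2)>1$ contribute $O(NBC\cL/P)$ to $\cS$, and those with $0<|a|\le2D/R$ contribute $O(NBC\cL/R)$.

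Take $R=\cL^{K+1}$. We discard the terms with $(c_1,c_2)>1$, restrict by symmetry to $a>0$, and insert a smooth cutoff supported on $a\ge D/R$. We then separate the variables $z_i,c_i,a$ in $W$. The vector \eqref{eq:w} is integral exactly when $(z_2/z_1)c_1^3\equiv c_2^3\pmod a$. We are left with sums $\sum_m\cT_k(\kappa)$, where
\begin{gather}
\cT_k(\kappa)=\sum_{p\in\cP_1}\sum_{a\ge1}\ \sum_{\det(z_1,z_2)=kp^3a}\beta'_{z_1}\beta''_{z_2}\,\kappa(a,z_2/z_1),\label{eq:T}\\
\kappa(a,\rho)=\omega(a/D)\sum_{\substack{(c_1,c_2)=1\\\rho c_1^3\equiv c_2^3\ (a)}}\gamma_{c_1}\gamma'_{c_2}.\label{eq:kappa}
\end{gather}
The functions $\beta',\beta''$ are $\beta,\bar\beta$ multiplied by exponentials $e(\xi\cdot z/\sqrt N)$, and $\omega$ is smooth and supported on $[1/R,O(1)]$. We may assume that all of these coefficients are bounded by $1$. Our estimates will depend at most polynomially on the frequencies introduced by separating variables. So it suffices to show that $\sum_m\cT_k(\kappa)\ll NBC\cL^{-K'}$ for every $K'$.

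By a \emph{kernel} we mean a function $f(a,\rho)$ of a positive integer $a$ and a unit $\rho$ modulo $a$. We write $f(a,\rho)=\sum_{\psi\bmod a}\widehat f(a,\psi)\psi(\rho)$, and we put $f(a,n/n')=0$ unless $(nn',a)=1$. The definition \eqref{eq:T} makes sense for any kernel. Given $z_1$ and the determinant there are $O(1)$ choices of $z_2$, so
\begin{equation}\label{eq:trivial}
\cT_k(f)\ll NDP\max|f|.
\end{equation}
By \eqref{eq:D}, a bound $\cT_k(f)\ll Z^{-3}NDP$ contributes only $O(NBC/Z)$ to the sum over $m$. The next proposition is our main tool for proving such bounds.

\begin{proposition}\label{prop:tri}
There is an absolute constant $c_0\ge1$ with the following property. Suppose that $f$ is a kernel supported on $D/Z\le a\ll D$, that $|f|\le1$, and that $|\cT_k(f)|\ge Z^{-4}NDP$. Then there are kernels $f_1,f_2,f_3$ supported on $Z^{-c_0}D\le a\le Z^{c_0}D$ and functions $u_1,u_2,u_3$ on $\cP_1$, all bounded by $1$, such that the sum
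\begin{equation}\label{eq:U}
\cU=\sum_{a_1,a_2,a_3}\ \sum_{q_1,q_2,q_3\in\cP_1}\ \prod_{i=1}^3u_i(q_i)\cdot
f_1\Big(a_1,\frac{q_2^3a_2}{q_3^3a_3}\Big)\,\overline{f_2\Big(a_2,\frac{q_1^3a_1}{q_3^3a_3}\Big)}\,f_3\Big(a_3,\frac{q_2^3a_2}{q_1^3a_1}\Big)
\end{equation}
satisfies $|\cU|\ge Z^{-c_0}D^3P^3$. Moreover, for $i=1,2$ there is $h_i\le Z^{c_0}$ such that $f_i(a,\cdot)=0$ unless $(a,h_i)=1$, and
\begin{equation}\label{eq:inherit}
|\widehat f_i(a,\psi)|\le\sum_{\psi_0\bmod h_i}|\widehat f(h_ia,\psi_0\psi)|.
\end{equation}
\end{proposition}

For the proof, define a \emph{configuration} to be an isomorphism class of oriented lattices equipped with a tuple of primitive vectors. We write $[\ ,\ ]$ for the determinant in an oriented basis. A configuration of two independent vectors is determined by their bracket and by their ratio modulo the bracket.

For three vectors $y,z,z'$, suppose that $[z,y]=n\ne0$, $[z',y]=n'$ and $[z,z']=n''$. Choose a basis with $y=(1,0)$, $z=(r,-n)$ and $z'=(r',-n')$. The configurations then correspond to the solutions of
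\begin{equation}\label{eq:config}
nr'-n'r=n'',\qquad (r,n)=(r',n')=1,
\end{equation}
up to the translation $(r,r')\mapsto(r+n,r'+n')$. There are at most $\gcd(n,n')$ of them. There are none unless the three pairwise greatest common divisors of $n,n',n''$ are equal.

\begin{proof}[Proof of Proposition~\ref{prop:tri}]
Below, $H_1,H_2,H_3$ are bounded powers, each sufficiently large in terms of the preceding steps.

\emph{Step 1: Cauchy's inequality in one vector.}
The vectors $z_1,z_2$ in \eqref{eq:T} lie in a common lattice $\Lambda$ of level $k$, on which $[\ ,\ ]=\det/k$. Apply Cauchy's inequality in $z=z_1$, and extend the sum to all $z$ which are primitive in $\Lambda$. With a smooth compactly supported majorant $V\ge0$, we obtain
\begin{equation}\label{eq:step1}
\sum_\Lambda\sum_{p,q\in\cP_1}\sum_{z,x,y\in\Lambda}V(z/\sqrt N)\,\overline{\beta''_x}\beta''_y\,\overline{f(v,x/z)}f(a,y/z)\gtrsim ND^2P^2,
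\end{equation}
where $[z,x]=p^3v$ and $[z,y]=q^3a$. If $\Delta=[x,y]$, then $\Delta\ll DP^3$ and
\begin{equation}\label{eq:z}
\Delta z=q^3a\,x-p^3v\,y.
\end{equation}

Fix $p$ and $q$. By Lemma~\ref{lem:lattice}, each configuration $(z,x,y)$ occurs $O(N\cL/p^3v)$ times. For given $a,v$, \eqref{eq:config} shows that there are at most $2E$ configurations with $0<|\Delta|\le E$. If $\Delta=0$, then $q^3a=p^3v$, and there are at most $p^3v$ configurations. So the number of terms with $|\Delta|\le E$ is
\[
\ll ND\cL^2(1+E/P^3).
\]
We may therefore remove from \eqref{eq:step1} the terms with $p=q$ and those with $|\Delta|\le DP^3/H_1$.

Using \eqref{eq:z}, separate the variables $q,a,v$ in $V$, with $x,y,p$ as parameters. We find that
\begin{equation}\label{eq:G}
\sum_p\sum_{\Lambda,x,y}|G_p(x,y)|\gtrsim ND^2P^2,\qquad G_p(x,y)=\sum_{q\ne p}u(q)\sum_z\overline{f''(v,x/z)}f'(a,y/z).
\end{equation}
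Here $|x|^2,|y|^2\ll N$ and $|\Delta|>DP^3/H_1$. We have $|u|\le1$, and $f',f''$ are obtained by multiplying $f$ by functions of the modulus of absolute value at most $1$. We keep this notation when further such factors are absorbed.

\emph{Step 2: passage to configurations.}
The number $G_p(x,y)$ depends only on $p$ and the configuration $(x,y)$. There are $O(D^2P^6)$ such configurations, and by Lemma~\ref{lem:lattice} each occurs $O(N\cL H_1/DP^3)$ times in \eqref{eq:G}. By Cauchy's inequality,
\[
\cV:=\sum_p\ \sum_{\text{configurations }(x,y)}V_1(\Delta/DP^3)\,|G_p(x,y)|^2\gtrsim D^4P^3,
\]
where $V_1\ge0$ is a smooth majorant supported on $1/(2H_1)\le|\cdot|\ll1$.

Expanding the square gives a sum over configurations $(x,y,z,z')$, with variables $q',a',v'$ attached to $z'$. We still write $\Lambda$ for the underlying lattice. The vectors $x,z,z'$ all lie in $\Lambda'=\Z z+p^3\Lambda$, so $[z,z']=p^3t$ for an integer $t$. Taking the bracket of \eqref{eq:z} with $z'$ gives
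\begin{equation}\label{eq:switch}
\Delta t=q'^3a'v-q^3av'.
\end{equation}
In particular $t\ll DH_1$.

\emph{Step 3: summation over $x$.}
Given $(y,z,z')$, the conditions $[z,x]\ll DP^3$ and $[x,y]\ll DP^3$ confine $x$ to a parallelogram. It contains $O(D^2/a)=O(DZ)$ primitive vectors of $\Lambda'$.

If $t=0$, then $z'=z$. These terms contribute $O(ZD^3P^5)$ to $\cV$, which is negligible by \eqref{eq:D}. For fixed $p,q,q'$ with $p\ne q,q'$, the number of configurations $(y,z,z')$ with $0<|t|\le E$ is
\begin{equation}\label{eq:triples}
\ll E\sum_{a,a'}(a,a',p^3)\ll ED^2
\end{equation}
by \eqref{eq:config}. So we may assume that $|t|>D/H_2$, and we may fix the sign of $t$.

We now let $x$ run over all primitive vectors of $\Lambda'$. The additional vectors lie in $\Lambda'\cap p\Lambda$, which has index $p$ in $\Lambda'$. There are $O(DZ/P)$ of them for each triple, so their contribution is negligible. Using \eqref{eq:switch}, separate the variables $q,q',a,a',v,v'$ in $V_1$, with $t$ as a parameter.

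The sum over $x$ now involves only $v$, $v'$, $x/z$ and $x/z'$, all of which can be computed in $\Lambda'$. It therefore depends only on the configuration $(z,z')$ in $\Lambda'$, that is, on $t$ and on $z'/z$ modulo $t$. In particular it does not depend on $p,q,q',a,a'$. It is $O(DH_2)$. Thus there is a kernel $f^*$ bounded by $1$ for which
\begin{equation}\label{eq:step3}
\sum_p\sum_{q,q'\ne p}u(q)u'(q')\sum_{(y,z,z')}f'(a,y/z)\overline{f''(a',y/z')}f^*(|t|,z'/z)\gtrsim D^3P^3.
\end{equation}
The inner sum is over configurations with $n=q^3a$, $n'=q'^3a'$ and $n''=p^3t$ in the notation of \eqref{eq:config}.

\emph{Step 4: removal of common factors.}
Let $g=\gcd(n,n')$. By \eqref{eq:triples} we may discard the terms with $q=q'$ and those with $p\mid(a,a')$. If $g>H_3$ in one of the remaining terms, then $q\mid a'$, $q'\mid a$ or $(a,a')>H_3$. This holds for $O(D^2/H_3)$ pairs $(a,a')$, so we may assume that $g\le H_3$.

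Write $a=h_1a_1$, $a'=h_2a_2$ and $|t|=h_3a_3$, where $h_i\mid g^\infty$ and $(a_i,g)=1$. We have
\[
\sum_{g\le H_3}g\sum_{h\mid g^\infty,\ h>H_3^6}\frac1h\ll\frac{Z^\ep}{H_3}.
\]
So we may assume that each $h_i\le H_3^6$, and we then fix $h_1,h_2,h_3$. Put $h=h_1h_2h_3$ and $(q_1,q_2,q_3)=(q,q',p)$. The three numbers $q_ia_i$ are pairwise coprime and prime to $h$. The identity $n''y=nz'-n'z$ gives
\begin{equation}\label{eq:ratios}
y/z\equiv-n'/n''\pmod{a_1},\quad y/z'\equiv n/n''\pmod{a_2},\quad z'/z\equiv n'/n\pmod{a_3}.
\end{equation}
Modulo $h_1,h_2,h_3$ these three ratios are $1/r$, $1/r'$ and $r'/r$ respectively. We fix these three residues, as well as the residues of all $a_i$ and $q_i$ modulo $h$. This costs a bounded power.

Given pairwise coprime $q_ia_i$ in the chosen classes, the coprimality conditions in \eqref{eq:config} are automatic at primes not dividing $g$. Since $(n/g,n'/g)=1$, the number of configurations is $g/h$ times the number of pairs of units $r,r'$ modulo $h$ which have the prescribed residues and satisfy
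\[
(n/g)r'-(n'/g)r\equiv n''/g\pmod h.
\]
This number is at most $H_3$, and it is the same for all of the remaining $a_i,q_i$.

By \eqref{eq:ratios}, the sum \eqref{eq:step3} now has the shape \eqref{eq:U}, apart from the condition that the $q_i$ be distinct. Dropping this condition has a negligible effect. For $i=1,2$, the value $f_i(a,\rho)$ is a factor depending on $a$, of modulus at most $1$, times $f(h_ia,\rho')$. Here $\rho'$ is fixed modulo $h_i$ and is a fixed unit times $\rho$ modulo $a$. This gives \eqref{eq:inherit}.
\end{proof}

We return to the kernel \eqref{eq:kappa}. Each cube root of $\rho$ modulo $a$ equals $c_2/c_1$ for at most one coprime pair, because $a\ge D/R>4^JC^2$. Hence $\kappa\ll Z^\ep$. Let $\chi$ be the primitive character which induces $\psi^3$. Since $a$ has $O(1)$ prime factors above $P$, we have
\begin{equation}\label{eq:hat}
\widehat\kappa(a,\psi)=\frac{\omega(a/D)C^2}{\varphi(a)}\big(s(\chi)+O(1/P)\big),\qquad
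s(\chi)=\frac1{C^2}\sum_{c_1}\gamma_{c_1}\chi(c_1)\sum_{c_2}\gamma'_{c_2}\bar\chi(c_2).
\end{equation}
Here $C^2/\varphi(a)\le1$ and $|s(\chi)|\le1$. Define the bounded powers
\[
H=Z^{8c_0+2},\qquad Q=H^{40},\qquad Q'=Q^{100}.
\]
We write $\kappa=\kappa_1+\kappa_2+\kappa_3$ according to the following three cases:
\begin{enumerate}
\item $\cond\psi^3>Q$;
\item $\cond\psi^3\le Q$ and $\cond\psi>Q'$;
\item $\cond\psi^3\le Q$ and $\cond\psi\le Q'$.
\end{enumerate}
By orthogonality, the sum of $|s(\chi)|$ over the characters of any one conductor up to $Q$ is $O(1)$. Thus
\begin{equation}\label{eq:l1}
\sum_\psi\big(|\widehat\kappa_2(a,\psi)|+|\widehat\kappa_3(a,\psi)|\big)\ll Z^\ep,
\end{equation}
and each $\kappa_i$ is bounded by $Z$. It remains to estimate the three sums $\sum_m\cT_k(\kappa_i)$.

\section{The case of generic characters}\label{sec:generic}

\begin{proposition}\label{prop:generic}
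For every $m$ we have $|\cT_k(\kappa_1)|<Z^{-3}NDP$.
\end{proposition}

\begin{proof}
Suppose otherwise, and apply Proposition~\ref{prop:tri} with $f=\kappa_1/Z$. For a modulus $a$, let $\mathbb E_r$ denote $P^{-1}$ times the sum over $r\in\cP_1$ with $r\nmid a$. Put $\lambda(\psi)=\mathbb E_r\psi^3(r)$.

By Lemma~\ref{lem:char}, \eqref{eq:hat} and \eqref{eq:inherit}, all but $O(Z^{c_0}D/H)$ of the moduli $a\le Z^{c_0}D$ have the following properties:
\begin{equation}\label{eq:good}
\begin{gathered}
\lambda(\psi)\ll H^{-1}\ \text{ if }\cond\psi^3>H^4,\qquad\lambda(\psi)\ll H^{-3}\ \text{ if }\cond\psi^3>H^{12},\\
\widehat f_1(a,\psi)\ll Z^{c_0}H^{-10}\le H^{-9}\ \text{ for all }\psi.
\end{gathered}
\end{equation}
Fix such an $a$, and write $\phi=f_1(a,\cdot)$. Define
\[
G_{s,s'}(\rho)=\phi(\rho/s^3)\overline{\phi(\rho/s'^3)},\qquad
\Box(\rho)=\mathbb E_{s,s'}\big|\mathbb E_rG_{s,s'}(\rho r^3)\big|^2.
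\]
If $|u|,|u'|\le1$, then two applications of Cauchy's inequality give
\begin{equation}\label{eq:box}
\big|\mathbb E_{r,s}\,u(r)u'(s)\phi(\rho r^3/s^3)\big|^4\le\Box(\rho).
\end{equation}
By Parseval's identity and \eqref{eq:good},
\begin{equation}\label{eq:mean}
\frac1{\varphi(a)}\sum_\rho\Box(\rho)=\sum_\chi|\lambda(\chi)|^2\,\mathbb E_{s,s'}|\widehat G_{s,s'}(\chi)|^2
\ll H^{-2}+\sum_{\cond\chi^3\le H^4}\mathbb E_{s,s'}|\widehat G_{s,s'}(\chi)|^2.
\end{equation}
For each character $\chi$ modulo $a$ we have
\[
\widehat G_{s,s'}(\chi)=\sum_\psi\widehat\phi(\psi\chi)\overline{\widehat\phi(\psi)}\ \overline{(\psi\chi)^3(s)}\,\psi^3(s').
\]
Put $x_\psi=|\widehat\phi(\psi\chi)\widehat\phi(\psi)|$, so that $\sum x_\psi\le1$ and $x_\psi\ll H^{-18}$. By \eqref{eq:good} and \eqref{eq:few},
\[
\mathbb E_{s,s'}|\widehat G_{s,s'}(\chi)|^2\le\sum_{\psi,\psi'}x_\psi x_{\psi'}|\lambda(\psi\bar\psi')|^2\ll H^{-6}+Z^\ep H^{12}H^{-18}.
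\]
A second use of \eqref{eq:few} shows that \eqref{eq:mean} is $O(Z^\ep H^{-2})$.

In \eqref{eq:U}, the factor $f_2$ does not involve $q_2$ and the factor $f_3$ does not involve $q_3$. For fixed $a_1=a$, $a_2$, $a_3$ and $q_1$, the sum over $q_2,q_3$ is therefore at most $P^2\Box(a_2/a_3)^{1/4}$ by \eqref{eq:box}. Each unit modulo $a$ arises from $O(Z^{2c_0}D^2/a)$ pairs $(a_2,a_3)$. We apply H\"older's inequality, and estimate the excluded moduli trivially, to get
\[
\cU\ll Z^{3c_0+\ep}H^{-1/2}D^3P^3=Z^{-c_0-1+\ep}D^3P^3.
\]
This contradicts Proposition~\ref{prop:tri}.
\end{proof}

\section{The case of cubic characters}\label{sec:cubic}

A cubic character is constant on the cubes $q_i^3$, so the last argument does not apply to $\kappa_2$. Here the cancellation comes from the moduli.

\begin{proposition}\label{prop:cubic}
For every $m$ we have $|\cT_k(\kappa_2)|<Z^{-3}NDP$.
\end{proposition}

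\begin{proof}
Suppose otherwise, and apply Proposition~\ref{prop:tri} with $f=\kappa_2/Z$. By \eqref{eq:inherit} and \eqref{eq:l1}, we have $\sum_\psi|\widehat f_i(a,\psi)|\le1$ for $i=1,2$. The characters $\psi_i$ which occur in $f_i$ satisfy
\begin{equation}\label{eq:conds}
\cond\psi_i^3\le Q,\qquad\cond\psi_i>Z^{-c_0}Q'.
\end{equation}
Fix the primitive characters which induce $\psi_1^3$ and $\psi_2^3$. For some choice, the corresponding part of $\cU$ has absolute value at least $Z^{-c_0}Q^{-4}D^3P^3$. The terms in which some $q_i$ divides $a_1a_2$ are negligible, so the dependence of $f_1$ and $f_2$ on the $q_i$ can be absorbed into the weights $u_i$.

Expand $f_3$ in characters $\psi_3$. The sum over $q_2$ is now $\sum u_2(q_2)\psi_3^3(q_2)$. Apply Lemma~\ref{lem:char} with $Q^5$ in place of $H$, and then Parseval's identity in the variable $a_2/a_1$ modulo $a_3$. This shows that the characters with $\cond\psi_3^3>Q^{20}$ contribute $O(Z^{3c_0}Q^{-5}D^3P^3)$, which is negligible. By \eqref{eq:few} we may then fix $a_3$ and $\psi_3$ to obtain
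\begin{equation}\label{eq:W}
\Big|\sum_{a_1,\psi_1}\sum_{a_2,\psi_2}\alpha(a_1,\psi_1)\alpha'(a_2,\psi_2)\,\psi_1(a_2)\overline{\psi_2(a_1)}\Big|\ge Q^{-25}D^2
\end{equation}
for some coefficients bounded by $1$.

Factor $\psi_i=\psi_i'\psi_i''$, where $\psi_i''$ is the product of the local components of order $3$ at primes other than $3$. Then $\cond\psi_i'\le9\cond\psi_i^3\le9Q$. The primitive character attached to $\psi_i''$ is $(\frac\cdot{\delta_i})_3$ for a squarefree Eisenstein integer $\delta_i\equiv1\pmod3$. Its conductor is $d_i=\delta_i\bar\delta_i$, and $d_i\ge Q^{98}$ by \eqref{eq:conds}.

Write $a_i=d_ie_i$. Fix coprime $e_1,e_2$, and fix the primitive characters attached to $\psi_1',\psi_2'$. The only factor in \eqref{eq:W} which involves both $\delta_1$ and $\delta_2$ is then
\[
\Big(\frac{\delta_2\bar\delta_2}{\delta_1}\Big)_3\overline{\Big(\frac{\delta_1\bar\delta_1}{\delta_2}\Big)_3}
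=1_{(\delta_1,\delta_2)=1}\Big(\frac{\bar\delta_2}{\delta_1}\Big)_3^2.
\]
This identity follows from cubic reciprocity and the rule $\overline{(\frac\mu\nu)_3}=(\frac{\bar\mu}{\bar\nu})_3$. Both sides vanish unless $(d_1,d_2)=1$.

Remove the condition $(\delta_1,\delta_2)=1$ by M\"obius inversion and apply \eqref{eq:cubic} with $U_i=Z^{c_0}D/e_i$. We may assume that $U_i\ge Q^{98}$, since otherwise the sum is empty. A common factor of norm $n$ multiplies the bound by $O(n^{-5/3})$, which is summable. Now sum over $e_1,e_2$ and over the $O(Q^4)$ choices of $\psi_1',\psi_2'$. The left side of \eqref{eq:W} is
\[
\ll Q^4Z^{2c_0+\ep}Q^{-32}D^2\ll Q^{-27}D^2,
\]
which is a contradiction.
\end{proof}

\section{The case of small conductors}\label{sec:small}

This is the only case in which we use the assumption that $\beta$ is balanced. Write $n=mp$, so that $n$ runs over $\prod_{j\notin I}\cP_j$ and $n^3\asymp N/D$. We first show that the lattices of level $n^3$ can be removed on average.

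\begin{lemma}\label{lem:remove}
Suppose that $|\phi_z|\le1$ and that $\phi$ is supported on primitive $z$ with $|z|^2\ll N$. Define
\[
E(n)=n^3\sum_{\Lambda\text{ of level }n^3}\Big|\sum_{z\in\Lambda}\phi_z\Big|^2.
\]
The mean of $E(n)$ over $n\in\prod_{j\notin I}\cP_j$ is at most $|\sum\phi_z|^2+O(N^2\cL/P)$.
\end{lemma}

\begin{proof}
We remove one prime at a time. Write $n=n'r$, where $r\in\cP_j$, and put $Y=Y_j$. It suffices to show, for fixed $n'$, that the mean of $E(n'r)$ over $r$ is at most $E(n')+O(N^2\cL/Y)$.

Let $\Lambda'$ have level $n'^3$. By Cauchy's inequality and Parseval's identity, the lattices $\Lambda\subset\Lambda'$ contribute at most
\begin{equation}\label{eq:split}
n'^3r^6\sum_{x\bmod r^3}\Big|\sum_{\substack{z\in\Lambda'\\z\equiv x\ (r^3)}}\phi_z\Big|^2=n'^3\sum_\xi\Big|\sum_{z\in\Lambda'}\phi_z\xi(z)\Big|^2
\end{equation}
to $E(n'r)$, where $\xi$ runs over the characters of $\Lambda'/r^3\Lambda'$. The trivial characters together give at most $E(n')$.

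Suppose that every non-zero vector of $\Lambda'$ is longer than $\lambda=n'^3Y^6/\sqrt N$. In a reduced basis of $\Lambda'$, the support of $\phi$ lies in a box with $O(N/n'^3)$ points whose sides are $\gg Y^6$. As $r$ varies, the non-trivial characters $\xi$ are separated by $\gg Y^{-6}$. By \eqref{eq:ls2}, their contribution to the sum of \eqref{eq:split} over $r$ is $\ll N\sum_{z\in\Lambda'}|\phi_z|^2$. Summing over $\Lambda'$ and dividing by $\#\cP_j$ gives $O(N^2\cL/Y)$.

A vector of content $g$ lies in $O((g,n'^3))$ lattices of level $n'^3$, so there are $O(\lambda^2)$ other lattices $\Lambda'$. Each contains $O(Y^3)$ lattices $\Lambda$, and each of these contains $O(N/n^3)$ points of the support. Their contribution is $\ll N^2\lambda^2/n'^3\ll N^2Y^{12}/D$, which is acceptable by \eqref{eq:D}.
\end{proof}

\begin{proposition}\label{prop:small}
For every $K'$ we have $\sum_m\cT_k(\kappa_3)\ll NBC\cL^{-K'}$.
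\end{proposition}

\begin{proof}
We use \eqref{eq:hat} and the identity $a/\varphi(a)=\sum_{d\mid a}\mu^2(d)/\varphi(d)$. These give
\[
\kappa_3(a,\rho)=\frac{\omega(a/D)C^2}a\sum_{\substack{d\le Q'^2,\ q\le Q'\\ d\mid a,\ q\mid a}}\frac{\mu^2(d)}{\varphi(d)}\sum_{\psi\bmod q}s_\psi\psi(\rho)+O(Z^{-4}),
\]
where $\psi$ is primitive and $|s_\psi|\le1$. The error term is acceptable by \eqref{eq:trivial}.

Put $\ell=32\operatorname{lcm}(d,q)$, which is prime to $n$. The divisibility conditions in \eqref{eq:T} become $\ell n^3\mid\det(z_1,z_2)$. The weight $\omega(a/D)D/a$ is a smooth function of $z_1,z_2,n$, and we separate these variables at the cost of a power of $\cL$.

For each point $v\in\mathbb P^1(\Z/\ell\Z)$ choose a representative vector, also denoted by $v$. Define $e_{v,\psi}(z)=\psi(x)$ if $z\equiv xv\pmod\ell$ for a unit $x$, and $e_{v,\psi}(z)=0$ otherwise. For primitive $z_1,z_2$ we have
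\[
1_{\ell\mid\det(z_1,z_2)}\,\psi(z_2/z_1)=\sum_v\overline{e_{v,\psi}(z_1)}\,e_{v,\psi}(z_2).
\]
Apply Cauchy's inequality and then Lemma~\ref{lem:remove}. The number of quadruples $(d,q,\psi,v)$ is at most a bounded power, so the error in that lemma is negligible. There are at most $B/C$ values of $n$, and $n^3\asymp N/D$. It therefore remains to bound $BC\,\Xi/N$, where
\[
\Xi=\sum_{d\le Q'^2}\frac1{\varphi(d)}\sum_{q\le Q'}\sum_{\psi,v}\Big|\sum_z\beta^*_ze_{v,\psi}(z)\Big|^2
\]
and $\beta^*$ is $\beta$ or $\bar\beta$ multiplied by an exponential $e(\xi_0\cdot z/\sqrt N)$.

For fixed $d$ and $q$, the functions $e_{v,\psi}$ are orthogonal on $(\Z/\ell\Z)^2$ and have mean square at most $1/\ell$. Since $\psi$ is primitive, their Fourier transforms are supported on points $\xi\in(\ell^{-1}\Z/\Z)^2$ whose order is divisible by $q$. By Bessel's inequality, the sum over $\psi,v$ is at most
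\[
\frac1\ell\sum_\xi\Big|\sum_z\beta^*_ze(\xi\cdot z)\Big|^2,
\]
taken over these points. For fixed $d$, each $\xi$ occurs for at most $\tau(32d)$ values of $q$. By \eqref{eq:ls2}, the terms of $\Xi$ with $\max(d,q)>V$ contribute $O(N^2\cL^2/V)$.

In the other terms we split $z$ into classes modulo $\ell$. Since $\beta$ is balanced, partial summation shows that they contribute $\ll V^{O(1)}(1+|\xi_0|)^4N^2\cL^{-K''}$ for every $K''$. The proposition follows on taking $V$ to be a large power of $\cL$ and then taking $K''$ large.
\end{proof}

Propositions~\ref{prop:generic}, \ref{prop:cubic} and \ref{prop:small} establish \eqref{eq:S}. This proves Proposition~\ref{prop:II}, and with it Theorems~\ref{thm:primes} and \ref{thm:main}.

\end{document}
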